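# Long-time behaviors of the two-component nonlinear Klein-Gordon equation and the periodic Toda fields: asymptotics of all finite-energy solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work describes the long-time behavior of every real finite-energy solution of the two-component nonlinear Klein-Gordon equation and, more generally, of the $n$-periodic two-dimensional Toda chain for each $n\ge2$. The known result for the two-component equation requires Schwartz data and assumes that there are no solitons. Here the data are arbitrary in $H^1\times L^2$. Reflection coefficients are constructed almost everywhere and are shown to account for the whole energy. The solution approaches, in the energy norm, a sum of $n-1$ dispersive waves with explicit amplitudes and slowly varying phases. In particular, it decays uniformly. Under a logarithmic integrability condition, the phases are also explicit.

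## 1 Introduction

A free Klein-Gordon (KG) wave on the line decays like $t^{-1/2}$, which is too slow for nonlinear terms to be neglected. For small, smooth, localized data they produce a logarithmic phase correction [1]. In the energy space, the available results are mostly local in space, such as the decay of small odd solutions [2]. Large solutions are best understood for integrable equations. One of these is the two-component nonlinear KG equation of Fordy and Gibbons [3],

$$u_{tt}-u_{xx}=-e^{2u}+e^{-u}\cosh 3v,\qquad v_{tt}-v_{xx}=-e^{-u}\sinh 3v. \tag{1.1}$$

With $(q_1,q_2,q_3)=(u+v,-2v,v-u)$, it is the case $n=3$ of the periodic two-dimensional Toda chain [3, 4]

$$q_{j,tt}-q_{j,xx}=e^{q_{j+1}-q_j}-e^{q_j-q_{j-1}},\qquad q_{j+n}=q_j\in\mathbb R,\qquad \sum_j q_j=0. \tag{1.2}$$

Sums over $j$ always run over one period. The case $n=2$ is the sinh-Gordon equation, and $v=0$ in (1.1) gives the Tzitzéica equation for $-u$. With $a_j=e^{(q_{j+1}-q_j)/2}$, the Lax pair of (1.2) is

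$$\begin{aligned}2\partial_x\psi_j&=q_{j,t}\psi_j+a_j\psi_{j+1}+a_{j-1}\psi_{j-1},\\ 2\partial_t\psi_j&=q_{j,x}\psi_j+a_j\psi_{j+1}-a_{j-1}\psi_{j-1},\end{aligned}\qquad \psi_{j+n}=\mu\psi_j, \tag{1.3}$$

where $\mu\ne0$ is the spectral parameter.

Long-time asymptotics for integrable equations go back to Zakharov and Manakov [5] and Its [6], and were made rigorous by Deift and Zhou [7]. The sine-Gordon equation was treated for Schwartz data in [8] and for weighted Sobolev data in [9]. For third-order Lax pairs, following work on the good Boussinesq equation [10], Huang, Wang and Zhu [11] studied the Tzitzéica equation. Wang, Yang and Zang [12] then studied (1.1), including higher-order terms. Both papers take Schwartz data and assume the absence of solitons. Tian and Tong [13] included solitons for complex Tzitzéica data, again of Schwartz type and under spectral assumptions.

This work considers the initial value problem for (1.2) with

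$$(q,q_t)|_{t=0}=(q^0,p^0)\in H^1(\mathbb R)\times L^2(\mathbb R) \tag{1.4}$$

and no further hypothesis. Write $p=q_t$. The conserved energy is

$$\mathcal E=\int\mathcal H\,dx,\qquad \mathcal H=\sum_j\Big[\tfrac12p_j^2+\tfrac12q_{j,x}^2+e^{q_{j+1}-q_j}-1\Big].$$

It controls the $H^1\times L^2$ norm, and hence $\|q\|_\infty$. By standard theory, the problem is therefore globally well posed in $H^1\times L^2$.

For such data we have neither continuity of the reflection coefficients nor a bound keeping their moduli away from $1$. Thus the usual contour deformation for the Riemann-Hilbert (RH) problem is unavailable. For $n\ge3$ the spectral problem is also not self-adjoint. We use three other tools.

1. The total turning of the planar polygon $(\psi_j)$ decreases in $x$, which replaces self-adjointness. This is a complex form of the sign-change principle for cooperative systems [14, 15], used as in the theory of Floquet bundles [16].
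2. An exact trace formula is proved by the step-by-step and semicontinuity method of Killip and Simon [17]. For self-adjoint problems of order two with $L^2$ coefficients, see [18, 19].
3. The RH problem is rescaled at a Lebesgue point of its jump, as spectral measures are in [20]. This gives weak local limits of the solution, and the trace formula turns them into strong convergence.

Section 2 states the results. Section 3 develops the spectral analysis in the energy space. Section 4 proves the long-time asymptotics.

## 2 Main results

For $1\le k\le n-1$ put

$$\alpha_k=\frac{\pi k}{n},\qquad m_k=2\sin\alpha_k,\qquad K_k(z)=\frac{\sin\alpha_k}{\cosh z-\cos\alpha_k}.$$

Write $\mu=e^{nz}$ with $z\in\mathbb C/2\pi i\mathbb Z$ and $|\operatorname{Im}z|\le\pi$, and let $\Sigma=\{z:\mu\in\mathbb R\}$. For $n=3$, the map $\lambda=e^z$ sends $\Sigma$ to the six rays of [12]. When $q=0$, the Lax pair has the solution $E(z)\mathbf e(z)$, where

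$$\mathbf e(z)=(e^{jz})_{j\in\mathbb Z},\qquad E(z)=e^{x\cosh z+t\sinh z}.$$

**Theorem 2.1.** *Let $q$ solve (1.2), (1.4).*

1. *For $z\notin\Sigma$, the $x$-part of (1.3) has a unique solution $\psi=E(z)X(x,t,z)$ such that $X$ is bounded in $x$ and $X\to\mathbf e(z)$ as $x\to-\infty$. It is analytic in $z$.*
2. *For each $k$ and almost every $\theta\in\mathbb R$, the boundary values below exist and*
$$\psi(\theta+i\alpha_k+i0)=\overline{\psi(\theta-i\alpha_k+i0)}+r_k(\theta)\,\psi(\theta-i\alpha_k+i0). \tag{2.1}$$
*The reflection coefficient $r_k(\theta)$ is independent of $(x,t)$, and $|r_k(\theta)|<1$.*
3. *Let $\nu_k=-\frac1{2\pi}\ln(1-|r_k|^2)$. Then*
$$\mathcal E=2n\sum_{k=1}^{n-1}m_k\int_{\mathbb R}\nu_k(\theta)\cosh\theta\,d\theta. \tag{2.2}$$

Inside the light cone $|x|<t$, define

$$\rho=\sqrt{t^2-x^2},\qquad \theta_0=\frac12\ln\frac{t-x}{t+x}.$$

Thus $t=\rho\cosh\theta_0$ and $x=-\rho\sinh\theta_0$.

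**Theorem 2.2.** *For every solution of (1.2), (1.4) there are real functions $\Theta_k(x,t)$, with $\|\partial_x\Theta_k(\cdot,t)\|_\infty=o(t^{-1/2})$, such that*

$$\begin{pmatrix}q_j\\ q_{j,x}\\ q_{j,t}\end{pmatrix}=\mathbf 1_{|x|<t}\operatorname{Re}\sum_{k=1}^{n-1}\begin{pmatrix}1\\ im_k\sinh\theta_0\\ im_k\cosh\theta_0\end{pmatrix}2\sqrt{\frac{\nu_k(\theta_0)}{m_k\rho}}\;e^{i(m_k\rho+2j\alpha_k+\Theta_k)}+o(1) \tag{2.3}$$

*in $L^2(\mathbb R)$ as $t\to\infty$. Moreover, $\|q(\cdot,t)\|_\infty\to0$, and the energy is distributed as follows.*

- ***Outside the light cone:*** *the energy in $|x|\ge t$ tends to zero.*
- ***Inside the light cone:*** *for $-1\le\xi_1<\xi_2\le1$,*
$$\int_{\xi_1t}^{\xi_2t}\mathcal H\,dx\longrightarrow 2n\sum_km_k\int_{\xi_1<-\tanh\theta<\xi_2}\nu_k(\theta)\cosh\theta\,d\theta. \tag{2.4}$$

**Theorem 2.3.** *Suppose in addition that*

$$\int\ln(2+|x|)\,\big(|q^0|+|p^0|\big)\,dx<\infty. \tag{2.5}$$

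*Then (2.3) holds with*

$$\Theta_k=\nu_k(\theta_0)\ln(m_k\rho)+\frac\pi4-\arg r_k(\theta_0)-\arg\Gamma(i\nu_k(\theta_0))-2\chi_k(\theta_0), \tag{2.6}$$

*where the value of $\Theta_k$ at zeros of $r_k$ is irrelevant, and*

$$\chi_k(\theta)=\lim_{\eta\downarrow0}\Big[\sum_{l=1}^{n-1}\int_\theta^\infty\nu_l(\theta')\operatorname{Im}K_l(\theta-\theta'+i\eta-i\alpha_k)\,d\theta'-\nu_k(\theta)\ln\eta\Big].$$

Condition (2.5) holds if $(1+|x|)^\sigma(q^0,p^0)\in L^2$ for some $\sigma>1/2$. For the equation (1.1), the leading terms in (2.3) are

$$u\sim-\frac{3^{1/4}}{\sqrt\rho}\sum_{k=1}^2\sqrt{\nu_k}\,\sin\Big(\sqrt3\rho+\Theta_k+\frac{\pi k}3\Big),\qquad v\sim-\frac{3^{-1/4}}{\sqrt\rho}\sum_{k=1}^2\sqrt{\nu_k}\,\cos\Big(\sqrt3\rho+\Theta_k+\frac{4\pi k}3\Big).$$

*Remark.* For $n=3$ and smooth $\nu_k$, integration by parts in $\chi_k$ produces the phase terms $\nu_k\ln(3\sqrt3\rho)+\nu_{3-k}\ln4$, as in [11, 12]. Our amplitudes agree with [11] but differ from those printed in [12]. The reconstruction formula of [12] takes the RH solution at $\lambda=0$ to be a matrix of determinant $e^{3u-3v}$, whereas that determinant must be $1$. No result of [12] is used below.

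*Remark.* The theorems give the leading order, and without (2.5) the phases are constructed from the solution itself. No rate of convergence can hold for all data in (1.4). Indeed, the energy in $|x|>t$ at time $t$ is at least the initial energy in $|x|>2t$, which may decay arbitrarily slowly.

## 3 Spectral analysis

Constants $C,c>0$ may depend on the solution and on a compact range of $\operatorname{Re}z$, but not on $(x,t)$. In this section they are also uniform along sequences of data that converge in $H^1\times L^2$.

### 3.1 Direct scattering problem

For non-real $\mu$, order the roots $z_1,\dots,z_n$ of $e^{nz}=\mu$ by increasing $|\operatorname{Im}z_l|$. The numbers $d_l=\cosh z_l$ then have strictly decreasing real parts. Put $\mathbf e^l=\mathbf e(z_l)$ and $E_l=E(z_l)$. In the coordinates $\psi=\sum c_l\mathbf e^l$, the $x$-part of (1.3) is $c_x=(D+B)c$, where $D=\operatorname{diag}(d_l)$ and

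$$\begin{aligned}B_{ll'}&=\frac1{2n}\sum_je^{j(z_{l'}-z_l)}\big[p_j+(a_j-1)e^{z_{l'}}+(a_{j-1}-1)e^{-z_{l'}}\big]\\ &=\frac1{2n}\sum_je^{j(z_{l'}-z_l)}\big[p_j+(\sinh z_l-\sinh z_{l'})q_j\big]+O(|q|^2).\end{aligned} \tag{3.1}$$

Since $\sum p_j=\sum q_j=0$, we have

$$|B|\le C(|p|+|q|)\le C\mathcal H^{1/2},\qquad |B_{ll}|\le C\mathcal H. \tag{3.2}$$

The following lemma is a form of the Hartman-Wintner theorem [21].

**Lemma 3.1.** *Consider any system $c_x=(D+B)c$ with $D$ constant and diagonal. Suppose that $B\in L^2$, $B_{kk}\in L^1$ and $|\operatorname{Re}(d_l-d_k)|\ge\kappa>0$ for $l\ne k$. Let $G_l$ be the bounded Green function of $\partial_x-(d_l-d_k)$. If $\delta=\|e^{-\kappa|\cdot|}*|B|\|_\infty$ is small in terms of the dimension, there is a solution $c=c_kf$ with $f_k=1$ and*

$$\ln c_k=d_kx+\int_{-\infty}^x\sum_lB_{kl}f_l,\qquad f_l(\pm\infty)=0,\qquad\|f_l\|_\infty\le C\delta,\qquad \|f_l-G_l*B_{lk}\|_2\le\frac{C\delta}{\kappa}\|B\|_2$$

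*for $l\ne k$. It is analytic in analytic parameters and continuous in $(B,B_{kk})\in L^2\times L^1$.*

*Proof.* The Riccati equation for $f$ is

$$f_l=G_l*\Big(B_{lk}+\sum_{l'\ne k}B_{ll'}f_{l'}-f_l\sum_{l'}B_{kl'}f_{l'}\Big).$$

Since $|G_l|\le e^{-\kappa|x|}$, this is a contraction on a ball of radius $C\delta$ in $C_0(\mathbb R)$. Young's inequality gives the $L^2$ estimate. ∎

Apply the lemma to $B$ restricted to distant half-lines. At each end of the line we obtain a basis of solutions $e^{d_lx}(\mathbf e^l+o(1))$. Hence every nonzero solution has *types* $k_\pm$, meaning that its direction tends to that of $\mathbf e^{k_\pm}$ as $x\to\pm\infty$. The solutions with $k_-\le k$ form a space of dimension $k$. Those with $k_+\ge k$ form a space of dimension $n-k+1$.

### 3.2 The eigenfunctions $X(x,t,z)$

For a vector with no zero component, define

$$s_j=\operatorname{Arg}\frac{\psi_{j+1}}{\psi_j}\in(-\pi,\pi],\qquad N(\psi)=\sum_j|s_j|.$$

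For $z\notin\Sigma$, let $\mathcal G(z)$ be the set of vectors with $N(\psi)=n|\operatorname{Im}z|$ for which every $\operatorname{Im}(\psi_{j+1}\bar\psi_j)$ has strictly the sign of $\operatorname{Im}z$. This cone contains $\mathbf e(z)$. It is open because $\sum s_j\equiv\arg\mu\pmod{2\pi}$. The next proposition constructs the Beals-Coifman eigenfunctions [22].

**Proposition 3.1.** *Theorem 2.1(1) holds, and $X(x,t,z)\in\mathcal G(z)$ for all $(x,t)$. Moreover, $X$ is continuous in the data.*

*Proof.* Let $\sigma_j=\operatorname{sgn}\sin s_j$. Where no component vanishes,

$$2\partial_x\arg\psi_j=a_j\Big|\frac{\psi_{j+1}}{\psi_j}\Big|\sin s_j-a_{j-1}\Big|\frac{\psi_{j-1}}{\psi_j}\Big|\sin s_{j-1}.$$

Almost everywhere $\partial_xN=\sum_j(\sigma_{j-1}-\sigma_j)\partial_x\arg\psi_j$, and so

$$2\partial_xN=-\sum_ja_j|\sin s_j|\Big[\Big|\frac{\psi_{j+1}}{\psi_j}\Big|(1-\sigma_j\sigma_{j-1})+\Big|\frac{\psi_j}{\psi_{j+1}}\Big|(1-\sigma_j\sigma_{j+1})\Big]\le0.$$

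The solutions having a zero component somewhere lie in finitely many locally rectifiable one-parameter families of complex hyperplanes. They therefore form a null set. By approximation, $N(\psi(x_2))\le N(\psi(x_1))$ for every solution, whenever $x_1<x_2$ and both sides are defined.

It follows that $k_+\le k_-$. By the dimension count above, there is exactly one line of solutions with $k_-\le k\le k_+$, and on it $k_-=k_+=k$. Normalizing at $-\infty$ gives $\psi^k=E_kX^k$. It solves a uniquely solvable linear system formed from the two bases, so it is analytic in $\mu$ and continuous in the data.

Fix $x$. At distant points on both sides of $x$, all solutions close to $\psi^k$ lie in $\mathcal G(z_k)$. Hence $N=n|\operatorname{Im}z_k|$ wherever $N$ is defined in a neighborhood of $\psi^k(x)$.

Take a vector in this neighborhood with all $\sigma_j\ne0$. If $\sigma_j\ne\sigma_{j-1}$, rotating its $j$-th component would change $N$. So all $\sigma_j$ agree, and $\sum s_j\equiv\arg\mu$ forces $\sigma_j=\operatorname{sgn}\operatorname{Im}z_k$. Thus the indefinite form $\operatorname{sgn}(\operatorname{Im}z_k)\operatorname{Im}(\psi_{j+1}\bar\psi_j)$ is nonnegative on the whole neighborhood. It must then be positive at $\psi^k(x)$. ∎

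In particular, $w_j^l=X^l_{j+1}/X^l_j$ is analytic, and its imaginary part has the sign of $\operatorname{Im}z_l$. Define zero-free analytic functions $T_l$ by $T_0=1$ and

$$X^l\to(T_l/T_{l-1})\,\mathbf e^l\qquad(x\to+\infty).$$

The system is traceless, so $T_n=1$.

For $C_c^\infty$ data, the defect of $\psi^l$ in the $t$-part of (1.3) solves the $x$-part. It is $o(E_l)$ at $-\infty$ and $O(E_l)$ at $+\infty$, so it vanishes. Hence $T_l$ is independent of $t$, and

$$\psi^l(x,t)=\mathcal T(x,t,\mu)\,\psi^l(0,0), \tag{3.3}$$

where the transfer matrix $\mathcal T$ is analytic for $\mu\neq0$ and real for real $\mu$.

These facts extend to all data by approximation. Indeed, the equations for $e^{\mp q_j/2}\psi_j$ along $\partial_x\pm\partial_t$ contain no derivative of $q$. Thus $\mathcal T$ is continuous under locally uniform convergence of $q$.

### 3.3 The exterior powers

Fix $k\in\{1,\dots,n-1\}$ and write $\mu=(-1)^ke^{ns}$, with $s=\theta+i\eta$ and $0<\eta<\pi/n$. Then

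$$z_k=s-i\alpha_k,\qquad z_{k+1}=s+i\alpha_k.$$

Put $Y=X^k\wedge X^{k+1}$.

**Proposition 3.2.**

1. *Each $T_l$ continues analytically across the half-line $(-1)^{l-1}\mu>0$ and is positive there.*
2. *For $\eta\le\pi/2n$, we have $\big|\ln|T_l|\big|\le C\eta^{-2}$ and $\ln|X^l|\le C\eta^{-2}$.*
3. *The function $Y$ continues analytically across the real $s$-axis, where $\bar Y=-Y$. Near the axis, $c\le|Y|\le C$. Its limits at $x=-\infty$ and $x=+\infty$ are $\mathbf e^k\wedge\mathbf e^{k+1}$ and $(T_{k+1}/T_{k-1})\,\mathbf e^k\wedge\mathbf e^{k+1}$.*

*Proof.* Let $U^l=X^1\wedge\dots\wedge X^l$ and $V^l=T_lX^{l+1}\wedge\dots\wedge X^n$. These are the normalized recessive solutions of the exterior power systems at $-\infty$ and $+\infty$, respectively. Let $\cap$ be the bilinear product dual to $\wedge$ under the volume form $\mathbf v=\mathbf e^1\wedge\dots\wedge\mathbf e^n$. With suitable signs in its definition,

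$$U^l\wedge V^l=T_l\mathbf v,\qquad X^l=\frac{U^l\cap V^{l-1}}{T_{l-1}},\qquad Y=\frac{U^{k+1}\cap V^{k-1}}{T_{k-1}}. \tag{3.4}$$

By Lemma 3.1, $U^l$ and $V^l$ are analytic as long as $\kappa_l=\operatorname{Re}(d_l-d_{l+1})>0$. This includes the half-line in (1).

On that half-line, the $l$-th exterior power system is real and irreducible, with nonnegative off-diagonal coefficients. Indeed, the corner entries acquire the factors $(-1)^{l-1}\mu^{\pm1}>0$. By the Perron-Frobenius theorem, $U^l$ is a constant times a vector that is positive near $-\infty$, and hence for all $x$. Likewise, $V^l$ represents a constant times a positive solution of the adjoint system. Their normalized pairing $T_l$ is positive. This proves (1).

Let $U^\perp$ be the part of $U=U^l$ complementary to $\mathbf e^1\wedge\dots\wedge\mathbf e^l$ in the eigenbasis. By (3.2),

$$\partial_x|U|^2\le-2\kappa_l|U^\perp|^2+C\mathcal H^{1/2}|U^\perp||U|+C\mathcal H|U|^2\le C\kappa_l^{-1}\mathcal H|U|^2.$$

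So $\ln|U^l|\le C/\kappa_l$, and similarly $\ln|V^l|\le C/\kappa_l$. Since $\kappa_l\ge c\eta$, we get $\ln|T_l|\le C/\eta$. Harnack's inequality in $\{\operatorname{Im}s>\eta/2\}$ gives $\ln|T_l|\ge-C\eta^{-2}$. Now (3.4) yields (2).

Near the axis $\kappa_{k\pm1}\ge c$, so $Y$ is analytic and bounded. The lower bound follows from $U^{k-1}\wedge Y\wedge V^{k+1}=T_{k+1}\mathbf v$. The limits extend from $\eta>0$ by Vitali's theorem. On the axis, $Y$ is a constant times a real bivector, and its limit $\mathbf e^k\wedge\overline{\mathbf e^k}$ is imaginary. ∎

### 3.4 The reflection coefficients

We use two standard facts for the strip $0<\eta<\pi/n$.

**(F1)** A harmonic function bounded locally by a power of $1/\eta$ has a boundary distribution on the real axis. These distributions converge if the functions converge locally uniformly under a common such bound [23, §3.1]. Call a zero-free analytic function $f$ *locally outer* if the boundary distribution of $\ln|f|$ is in $L^1_{\rm loc}$. By Schwarz reflection, $f$ is then locally an outer function times a zero-free function analytic across the axis.

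**(F2)** If analytic functions $w^{(l)}$ with imaginary parts of one fixed sign converge locally uniformly to $w$, then their boundary values satisfy

$$\limsup_l\int\chi\ln|\operatorname{Im}w^{(l)}|\,d\theta\le\int\chi\ln|\operatorname{Im}w|\,d\theta\qquad(0\le\chi\in C_c^\infty).$$

This is the upper semicontinuity of entropy [17, §5].

**Proposition 3.3.** *The functions $X_j^k$, $X_j^{k+1}$ and $T_k$ are locally outer. Almost everywhere on the real $s$-axis,*

$$X^k\wedge\overline{X^k}=Y,\qquad \overline{X^{k+1}}\wedge X^{k+1}=\frac{T_{k-1}T_{k+1}}{|T_k|^2}\,Y. \tag{3.5}$$

*Proof.* Fix $j$ and $t$, and write $w=w_j^k$. The $(j,j+1)$ component of $Y$ is

$$Y_j=X_j^kX_j^{k+1}(w_j^{k+1}-w_j^k), \tag{3.6}$$

which does not vanish in the strip. Let $\Lambda_x$ be the boundary distribution of $\ln|X_j^k(x)|^2$. We shall show that

$$\sigma_x=\Lambda_x+\ln|2\operatorname{Im}w(x)|-\ln|Y_j(x)|$$

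vanishes. In both limits taken below, $X_j^k$ has a nonzero limit in the strip. Proposition 3.2(2) and Harnack's inequality then give $\big|\ln|X_j^k|\big|\le C\eta^{-3}$, so (F1) applies.

*Step 1: $\sigma_x\ge0$.* For $C_c^\infty$ data, (3.4) shows that $X^k$ is analytic across the axis. To the left of the support, $\psi^k-E_k\mathbf e^k$ is a combination of the $E_l\mathbf e^l$ with $l<k$. So $X^k\to\mathbf e^k$ as $x\to-\infty$ on the axis as well.

The plane of $Y$ is real, so $X^k\wedge\overline{X^k}$ is a multiple of $Y$. Both solve the same equation and have the same limit, so they are equal. Thus $Y_j=-2i|X_j^k|^2\operatorname{Im}w$ and $\sigma_x=0$.

Now approximate general data. The distributions $\Lambda_x$ converge, and $\ln|Y_j|$ converges in $L^1_{\rm loc}$ by analyticity. By (F2), $\ln|\operatorname{Im}w|\in L^1_{\rm loc}$ and $\sigma_x\ge0$.

*Step 2: $\sigma_x$ is independent of $x$.* Fix $x'$ and put $y(x)=\psi^k(x)/\psi^k_j(x')$. Using the transfer matrix in both directions gives

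$$\big|\ln|y_j(x)|\big|\le C_{x,x'}+C\sum_l\big(|\ln w_l^k(x)|+|\ln w_l^k(x')|\big).$$

The logarithms on the right have bounded imaginary parts, so they are locally in the Hardy class $H^2$. Hence the boundary distribution of $\ln|y_j(x)|$ is its pointwise boundary value.

For almost every $\theta$, the boundary value of $y$ is a solution lying in the plane of $Y$. Thus $y\wedge\bar y$ is an $x$-independent multiple of $E_kE_{k+1}Y$. Comparing the $(j,j+1)$ components at $x$ and $x'$ gives $\sigma_x=\sigma_{x'}$.

*Step 3: $\sigma_x\le0$.* As $x\to-\infty$, the functions $X_j^k$, $w$ and $Y_j$ tend to their values for $q=0$. By (F1) and (F2), $\limsup\langle\sigma_x,\chi\rangle\le0$ for $\chi\ge0$.

Therefore $\sigma_x=0$ and $X_j^k$ is locally outer. Also $X^k\wedge\overline{X^k}=\pm Y$, with a sign independent of $x$. Since $\operatorname{Im}w<0$ and $Y_j/i>0$ near $x=-\infty$, the sign is $+$.

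The same three steps apply to $\widehat X=(T_k/T_{k+1})X^{k+1}=(U^{k+1}\cap V^k)/T_{k+1}$, which is normalized at $+\infty$. They show that $\widehat X_j$ is locally outer and give the second identity in (3.5). Finally, (3.6) gives

$$T_k=T_{k+1}X_j^k\widehat X_j\,(w_j^{k+1}-w_j^k)/Y_j.$$

Every factor is locally outer, because $\operatorname{Im}(w_j^{k+1}-w_j^k)>0$. ∎

The first identity in (3.5) says that $\psi^{k+1}-\overline{\psi^k}$ is a multiple of $\psi^k$. This is (2.1), and $r_k$ is independent of $(x,t)$ by (3.3). The second identity becomes

$$1-|r_k|^2=\frac{T_{k-1}T_{k+1}}{|T_k|^2}. \tag{3.7}$$

This proves Theorem 2.1(2).

### 3.5 The trace formula

In the gauge $e^{q_j/2}\psi_j$, which leaves every $T_l$ unchanged, $B$ is replaced by

$$\widetilde B_{ll'}=\frac1{2n}\sum_je^{j(z_{l'}-z_l)}\big[p_j+q_{j,x}+(a_{j-1}^2-1)e^{-z_{l'}}\big].$$

Let $\lambda=e^{z_1}\to+\infty$ through real values, and put $\omega_l=e^{z_l-z_1}$. Lemma 3.1 applies on the whole line with $k=1$, $\kappa\asymp\lambda$ and $\delta=O(\lambda^{-1/2})$. It gives $\lambda f_l-2\widetilde B_{l1}/(1-\omega_l)\to0$ in $L^2$. Since $\operatorname{Re}\frac2{1-\omega_l}=1$, Parseval's identity yields

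$$\lambda\ln T_1\to\frac1{2n}\int\sum_j\Big[\tfrac12(p_j+q_{j,x})^2+a_j^2-1\Big]dx=\frac{\mathcal E+\mathcal P}{2n},\qquad \mathcal P=\int\sum_jp_jq_{j,x}\,dx. \tag{3.8}$$

The $x$-part of (1.3) has the symmetry $(q_j,p_j,\psi_j,z)\mapsto(-q_{-j},p_{-j},\psi_{-j},-z)$. Hence $\lambda^{-1}\ln T_1\to(\mathcal E-\mathcal P)/2n$ as $\lambda\downarrow0$.

Take $C_c^\infty$ data and let $\theta\to+\infty$. Conjugate the system by $I+Q$, where $Q_{ll'}=\widetilde B_{ll'}/(d_{l'}-d_l)$ for $l\ne l'$ and $Q_{ll}=0$. The new perturbation is $O(e^{-\theta})$ in $L^1$. The Volterra equations for $U^l,V^l$, together with the symmetry, give $T_l=1+O(e^{-|\theta|})$ uniformly in the closed strip. By (3.7), $T_l$ has no zeros on the boundary.

Choose $\ln T_l$ real on the half-line of Proposition 3.2(1), and define $g(z_l)=\ln T_l-\ln T_{l-1}$. Then $g$ is analytic off $\Sigma$, tends to zero at both ends of the cylinder, and satisfies $g(\bar z)=\overline{g(z)}$. By (3.7), its only jumps are $\mp2\pi\nu_l$ on crossing $\operatorname{Im}z=\pm\alpha_l$ upwards. Note that

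$$2iK_l(z)=\coth\frac{z-i\alpha_l}2-\coth\frac{z+i\alpha_l}2. \tag{3.9}$$

Cauchy's formula with kernel $\frac12\coth\frac{z'-z}2$ therefore gives, for real $z=z_1$,

$$\ln T_1=\sum_l\int K_l(z-\theta)\nu_l(\theta)\,d\theta. \tag{3.10}$$

For real $z$ we have $0<e^{\pm z}K_l(z-\theta)\le Ce^{\pm\theta}$, with limit $m_le^{\pm\theta}$ as $z\to\pm\infty$. Fatou's lemma, followed by dominated convergence, turns (3.8) and (3.10) into

$$\mathcal E\pm\mathcal P=2n\sum_lm_l\int\nu_le^{\pm\theta}\,d\theta. \tag{3.11}$$

Finally, approximate general data by $C_c^\infty$ data. By (3.7), (F1) and Proposition 3.3, the measures $\nu_l\,d\theta$ converge as distributions to those of the limiting data. Their masses are bounded by (3.11), so (3.10) passes to the limit. Since (3.8) holds for all finite-energy data, so does (3.11). This completes the proof of Theorem 2.1.

## 4 Long-time asymptotics of the problem (1.2), (1.4)

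Fix $k$ and omit it from $\alpha_k,m_k,r_k,\nu_k,T_k$ when no confusion can arise. We have

$$E_k/E_{k+1}=e^{-i\phi},\qquad \phi=m(x\sinh s+t\cosh s)=m\rho\cosh(s-\theta_0),$$

so $\theta_0$ is the critical point. For $|x|<t$, define the demodulated field

$$Z_k=\frac{-i}{2n}\sqrt{\frac\rho m}\,\frac{e^{-im\rho}}{\cosh\theta_0}\sum_je^{-2ij\alpha}\big(p_j+im\cosh\theta_0\,q_j\big). \tag{4.1}$$

Formula (2.3) corresponds to $Z_k\approx\sqrt{\nu_k}\,e^{i\Theta_k}$.

### 4.1 Estimates for the eigenfunctions

**Lemma 4.1.** *In a small upper half-disc about any real point, and uniformly in $(x,t)$,*

$$|X^k/T|^2+|X^{k+1}|^2\le Ch,\qquad h=1+\sum_j\operatorname{Im}\frac1{w_j^k-w_j^{k+1}}.$$

*The function $h$ is harmonic and at least $1$ in the whole strip.*

*Proof.* The last claim follows from Proposition 3.1. On the axis, (3.5)–(3.7) give

$$(1-|r|^2)|X_j^k|^2+|X_j^{k+1}|^2=2|Y_j|\operatorname{Im}\frac1{w_j^k-w_j^{k+1}}.$$

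So the inequality holds there almost everywhere.

Take a small triangle with base $[\theta_1,\theta_2]$ and base angles $\pi/8$. Multiply $X^k/T$ and $X^{k+1}$ by

$$\exp\big[-A(s-\theta_1)^{-2}-A(\theta_2-s)^{-2}\big].$$

For large fixed $A$, Proposition 3.2(2) bounds the products on the slanted sides. By Proposition 3.3 they belong to the Smirnov class of the triangle. Their squared moduli are therefore at most the Poisson integrals of their boundary values, and hence at most $Ch$. The multiplier is bounded below near the middle of the base. ∎

**Lemma 4.2.** *Let $\theta$ range over a compact set and let $\kappa>0$. For all sufficiently small $\delta>0$ and $0<\eta\le\delta$, the coordinates $c_l$ of $X^k(x)$ satisfy the following.*

1. *If $\int_{|x'-x|\le1/\delta}\mathcal H\le\delta$, then $|c_l|\le\kappa|c|$ for $l\notin\{k,k+1\}$, and $|c_{k+1}|\le|c_k|+\kappa|c|$.*
2. *If $\int_{|x'-x|\le1/(\delta\eta)}\mathcal H\le\delta^3\eta$, then $|c_l|\le\kappa|c|$ for all $l\ne k$.*

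*The same holds for $X^{k+1}$ with $k$ and $k+1$ interchanged.*

*Proof.* Suppose (1) fails along a sequence with $\delta\to0$. After translation and normalization, a subsequence of the solutions converges to a nonzero free solution at a real $s=\theta$. Its values lie in the closed cone $\mathcal K$ of limits of vectors of $\mathcal G(z)$ as $z\to\theta-i\alpha$.

The free system splits into blocks spanned by $\mathbf e(\theta\pm i\pi l/n)$, with $0\le l\le n$ and $l\equiv k\pmod 2$. These blocks have distinct growth rates. Letting $x\to\pm\infty$ shows that the two extreme blocks present in the solution contain nonzero vectors of $\mathcal K$.

After multiplication by a constant, such a vector has a nonzero real part $e^{j\theta}\cos(\pi lj/n+\gamma)$. Any zero of this sequence lies between terms of opposite signs. So all sufficiently close sequences have $lJ/n+O(1)$ sign changes on $0\le j\le J$. On the other hand, a vector of $\mathcal G(z)$ turns monotonically by steps less than $\pi$, so its real part has $J|\operatorname{Im}z|/\pi+O(1)$ sign changes. Both errors depend only on $n$. Taking $J$ large gives $l=k$.

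Thus only $c_k$ and $c_{k+1}$ survive in the limit, and

$$0\ge\operatorname{Im}(\psi_1\bar\psi_0)=e^\theta\sin\alpha\,\big(|c_{k+1}|^2-|c_k|^2\big).$$

This contradiction proves (1).

Under the hypothesis of (2), part (1) applies throughout $|x'-x|\le1/(2\delta\eta)$. We may assume that all $|c_l/c_k|\le2$ there. The ratio $f=c_{k+1}/c_k$ satisfies

$$f_x=(d_{k+1}-d_k)f+O(\mathcal H^{1/2}),\qquad \operatorname{Re}(d_k-d_{k+1})\ge c\eta.$$

Integrating from the left endpoint and using Cauchy-Schwarz gives $|f(x)|\le2e^{-c/(2\delta)}+C\delta$. For $X^{k+1}$, integrate from the right endpoint. ∎

### 4.2 The reduced RH problem

Call $\theta_*$ *regular* if all of the following hold:

- $T$ has a finite nonzero nontangential limit $T_*$ at $\theta_*$;
- $|r(\theta_*)|<1$;
- $\theta_*$ is a Lebesgue point of $r$, $1/T$, $rT/\bar T$ and $(1-|r|^2)T$.

These four functions are locally bounded by (3.7), so almost every point is regular. Fix a regular $\theta_*$.

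For $\eta>0$, let $F(s)$ be the $2\times2$ matrix whose columns are the coordinates $(c_k,c_{k+1})$ of $T_*X^k/T$ and of $X^{k+1}$. For $\eta<0$, put $F(s)=\sigma_1\overline{F(\bar s)}\sigma_1$. Here and below, $\sigma_1,\sigma_3$ are Pauli matrices. On the axis $\overline{\mathbf e^k}=\mathbf e^{k+1}$, so (2.1) and its conjugate give

$$F_-=F_+e^{-i\phi\sigma_3/2}S(\theta)e^{i\phi\sigma_3/2},\qquad S=\begin{pmatrix}T/T_*&0\\0&1\end{pmatrix}\begin{pmatrix}1-|r|^2&-r\\ \bar r&1\end{pmatrix}\begin{pmatrix}1&0\\0&\bar T_*/\bar T\end{pmatrix}. \tag{4.2}$$

The matrix $S$ is locally bounded, and

$$\omega(d):=\Big(\frac1d\int_{|\theta-\theta_*|\le d}|S(\theta)-S(\theta_*)|^2d\theta\Big)^{1/2}\to0\qquad(d\to0).$$

Put $x_*=-t\tanh\theta_*$ and $\rho_*=t/\cosh\theta_*$, and introduce the scales

$$\epsilon=(m\rho_*)^{-1/2},\qquad \ell=\frac{1}{m\epsilon\cosh\theta_*},\qquad x=x_*+\ell y.$$

Then $\theta_0=\theta_*-\epsilon y+O(\epsilon^2)$ for bounded $y$. Call a time $t$ *$M$-good* if

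$$\int_{|x-x_*|\le d}\mathcal H(x,t)\,dx\le\frac{Md}t\qquad\text{for all }d>0. \tag{4.3}$$

Until the end of Section 4.4, $t$ is large and $M$-good, and $y$ is bounded. Constants may depend on $\theta_*$, on $M$ and on the bound for $y$.

If $\eta\ge A\epsilon$, the integral in Lemma 4.2(2) is at most $C(A^{-1}+\delta^{-1}A^{-2})\eta$. So that lemma applies for $A\epsilon\le\eta\le\delta$ once $A$ is large. In this range $w_j^k$ and $w_j^{k+1}$ are close to $e^{s\mp i\alpha}$, and $h(\theta_*+i\eta)\le C$.

Harnack's inequality extends this bound to $\epsilon\le\eta\le2\eta_0$, where $\eta_0$ is small and fixed. Lemma 4.1 and the Poisson representation of $h$ now give, for such $\eta$,

$$|F(\theta_*+i\eta)|\le C,\qquad \int_{|\theta-\theta_*|\le\eta}|F_\pm|^2d\theta\le C\eta,\qquad |F(s)|\le\frac{C}{|\operatorname{Im}s|^{1/2}}\quad(|s-\theta_*|\le\eta_0). \tag{4.4}$$

### 4.3 Local parametrix at the critical point

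We use the parabolic cylinder model of [6, 7], with $r$ and $\nu$ evaluated at $\theta_*$. Put

$$b=\frac{e^{-3\pi i/4+\pi\nu/2}\,\Gamma(1-i\nu)\,\bar r}{\sqrt{2\pi}},\qquad\text{so that}\quad |b|^2=\nu.$$

With $\zeta_1=e^{-3\pi i/4}\zeta$ and $\zeta_2=e^{-\pi i/4}\zeta$, define

$$\Psi(\zeta)=\begin{pmatrix}e^{\pi\nu/4}D_{i\nu}(\zeta_1)&e^{-3\pi(\nu+i)/4}\,\bar b\,D_{-i\nu-1}(\zeta_2)\\ e^{\pi(\nu-i)/4}\,b\,D_{i\nu-1}(\zeta_1)&e^{-3\pi\nu/4}D_{-i\nu}(\zeta_2)\end{pmatrix}.$$

The recurrence relations for $D_a$ give

$$\Psi'=\left[-\frac{i\zeta}2\sigma_3+\begin{pmatrix}0&\bar b\\ b&0\end{pmatrix}\right]\Psi. \tag{4.5}$$

Set $P=\Psi e^{i\zeta^2\sigma_3/4}$ for $\operatorname{Im}\zeta>0$, and $P(\zeta)=\sigma_1\overline{P(\bar\zeta)}\sigma_1$ for $\operatorname{Im}\zeta<0$. By the expansions of $D_a$ [24, §16.5], $P$ is bounded, $\det P=1$, and

$$P(\zeta)=\big(I+O(\zeta^{-1})\big)(-\zeta)^{i\nu\sigma_3}\qquad(\operatorname{Im}\zeta\to+\infty,\ \operatorname{Re}\zeta\text{ bounded}). \tag{4.6}$$

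Comparing expansions as $\zeta\to-\infty$ shows that the columns satisfy $\Psi^{(2)}=\sigma_1\overline{\Psi^{(1)}}+r\Psi^{(1)}$ on $\mathbb R$. Hence $P$ has the jump (4.2), with $\phi$ replaced by $\zeta^2/2$ and $S$ by $S(\theta_*)$.

### 4.4 The error RH problem

Let $\zeta(s)=2\sqrt{m\rho}\,\sinh\frac{s-\theta_0}2$, so that $\phi=m\rho+\zeta^2/2$. Define

$$R(s)=e^{im\rho\sigma_3/2}F(s)e^{-im\rho\sigma_3/2}P(\zeta(s))^{-1}.$$

Then $R(s)=\sigma_1\overline{R(\bar s)}\sigma_1$ and $|R_+-R_-|\le C|F_+|\,|S-S(\theta_*)|$.

By Lemma 4.1, $R$ is locally of Hardy class on each side of the axis. So Cauchy's formula applies in $|s-\theta_*|<\eta_0$. Let $\mathcal D\subset\mathbb C\setminus\mathbb R$ be compact, let $\eta\ge\epsilon$ be small, and let $s_1,s_2\in\theta_*+\eta\mathcal D$. Using (4.4) and Cauchy-Schwarz on dyadic intervals, we obtain

$$\begin{aligned}|R(s_1)-R(s_2)|&\le C_{\mathcal D}\Big[\eta+\int_{|\theta-\theta_*|\le\eta_0}\frac{\eta\,|F_+|\,|S-S(\theta_*)|}{\eta^2+(\theta-\theta_*)^2}\,d\theta\Big]\\ &\le C_{\mathcal D}\Big[\eta+\sum_{l\ge0,\ 2^l\eta\le2\eta_0}2^{-l}\omega(2^l\eta)\Big]=:C_{\mathcal D}\,\widetilde\omega(\eta).\end{aligned} \tag{4.7}$$

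Here $\widetilde\omega(\eta)\to0$ as $\eta\to0$.

**Proposition 4.1.** *Every sequence of $M$-good times tending to infinity has a subsequence along which*

$$R(\theta_*+i\epsilon)\to\operatorname{diag}(\gamma,\bar\gamma),\qquad Z_k(x_*+\ell y,t)\rightharpoonup-ib\,\bar\gamma/\gamma\quad\text{in }L^2_{\rm loc}(dy),$$

*for some constant $\gamma\ne0$.*

*Proof.* By (4.3), $Z_k$ and $\ell B$ are bounded in $L^2_{\rm loc}(dy)$. Pass to a subsequence with $Z_k\rightharpoonup Z$. At $s=\theta_*+i\epsilon$, put

$$G(y)=e^{im\rho\sigma_3/2}Fe^{-i\phi\sigma_3/2}=R\,\Psi(\zeta(s)).$$

It is bounded by (4.4), and $\zeta(s)\to y+i$. By (3.1), (3.2) and (4.3), the quantities

$$\ell B_{ll},\qquad \ell B_{k+1,k}e^{-im\rho}-iZ_k,\qquad \ell B_{k,k+1}e^{im\rho}-\overline{iZ_k}$$

tend to zero in $L^1_{\rm loc}(dy)$. By Lemma 4.2(1), so do the terms in the equation for $G$ that involve the other $n-2$ coordinates. Also $\ell(\phi_x-m\rho_x)\to y+i$. After a further extraction, $G$ converges locally uniformly to a solution of

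$$G_\infty'=\left[-\frac{i(y+i)}2\sigma_3+\begin{pmatrix}0&\overline{iZ}\\ iZ&0\end{pmatrix}\right]G_\infty. \tag{4.8}$$

Write $G_\infty=R_\infty(y)\Psi(y+i)$. By (4.7), $R(\theta_*\pm iA\epsilon)\to R_\infty(y)$ for every fixed $A>0$. In particular, $R_\infty=\sigma_1\bar R_\infty\sigma_1$.

By Lemma 4.2(2), the off-diagonal entries of $R_\infty(y)P(y+iA)$ tend to zero as $A\to\infty$. By (4.6), $R_\infty(y)$ is therefore diagonal. It is nonzero, because $|X^k||X^{k+1}|\ge c|Y|\ge c$, the other coordinates are negligible, and $T(s)\to T_*$.

Thus $R_\infty=\operatorname{diag}(\gamma,\bar\gamma)$ with $\gamma(y)\ne0$. Now compare (4.5) and (4.8). The diagonal entries give $\gamma'=0$, and the $(2,1)$ entry gives $iZ=b\bar\gamma/\gamma$. ∎

### 4.5 The asymptotic solution in the energy space

Fix $L>1$ and partition $\mathbb R$ into intervals of length $L\sqrt t$. Let $Z_k^L(x,t)$ be the mean of $Z_k$ over the interval containing $x$. Set $Z_k^L=0$ if that interval is not inside the light cone.

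**Lemma 4.3.** *As $t\to\infty$, $|Z_k^L|\to\sqrt{\nu_k(\theta_0)}$ locally in measure with respect to $\theta_0$.*

*Proof.* At a regular point, Proposition 4.1 gives convergence along $M$-good times, since the limiting constant has modulus $|b|=\sqrt\nu$. By the Hardy-Littlewood maximal inequality, the velocities $x_*/t$ for which (4.3) fails have measure at most $C\mathcal E/M$, uniformly in $t$. Let $t\to\infty$ and then $M\to\infty$. ∎

*Proof of Theorem 2.2.* Let $\Theta_k^L=\operatorname{Arg}Z_k^L$, with $\operatorname{Arg}0=0$, except on the first $\sqrt{Lt}$ units of each interval. On those parts, interpolate linearly from the preceding value. Then $|\partial_x\Theta_k^L|\le2\pi/\sqrt{Lt}$.

Choose real $A_k\in C_c^\infty(\mathbb R)$ and define $\mathbf W=(W,\dot W)$ by

$$W_j^k=\frac{2A_k(\theta_0)}{\sqrt{m_k\rho}}e^{i(m_k\rho+2j\alpha_k+\Theta_k^L)},\qquad W_j=\operatorname{Re}\sum_kW_j^k,\qquad \dot W_j=\operatorname{Re}\sum_kim_k\cosh\theta_0\,W_j^k.$$

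Put $\mathbf q=(q,p)$, and use the linearized energy product

$$\langle\mathbf q,\mathbf W\rangle=\int\sum_j\big[p_j\dot W_j+q_{j,x}W_{j,x}+(q_{j+1}-q_j)(W_{j+1}-W_j)\big]dx.$$

On $W^k$ and on $\sinh\theta_0\,W^k$, the derivative $\partial_x$ acts as multiplication by $im_k\sinh\theta_0$, up to $O(t^{-1/2})$ in $L^2$. Also $|d\theta_0|=\rho^{-1}\cosh\theta_0\,dx$. Integrating and summing by parts, and using (4.1), we obtain

$$\begin{aligned}\langle\mathbf q,\mathbf W\rangle&=4n\sum_km_k\int A_k\operatorname{Re}\big(Z_ke^{-i\Theta_k^L}\big)\cosh\theta_0\,d\theta_0+o(1),\\ \langle\mathbf W,\mathbf W\rangle&=4n\sum_km_k\int A_k^2\cosh\theta\,d\theta+o(1).\end{aligned} \tag{4.9}$$

In the second line, summation over $j$ also leaves the products $W^kW^{n-k}$. These oscillate like $e^{2im_k\rho}$ and contribute $o(1)$, by one integration by parts away from $x/t=0$.

The functions $Z_k$ and $Z_k^L$ are bounded in $L^2_{\rm loc}(d\theta_0)$. On the support of $A_k$, the interpolation zones have $\theta_0$-measure $O(L^{-1/2})$. So $\operatorname{Re}(Z_ke^{-i\Theta_k^L})$ may be replaced in (4.9) by $|Z_k^L|$, with error $O_A(L^{-1/4})+o(1)$. By Lemma 4.3, it may then be replaced by $\sqrt{\nu_k}$.

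The potential is uniformly convex on bounded subsets of $\{\sum q_j=0\}$. Since $\|W\|_\infty\to0$, the energy and its differential at $\mathbf W$ agree with those of the linearized energy up to $o(1)$. Therefore

$$c\,\|\mathbf q-\mathbf W\|_{H^1\times L^2}^2\le\mathcal E+\tfrac12\langle\mathbf W,\mathbf W\rangle-\langle\mathbf q,\mathbf W\rangle+o(1).$$

Inserting the trace formula (2.2) gives

$$\limsup_{t\to\infty}\|\mathbf q-\mathbf W\|^2_{H^1\times L^2}\le C\sum_k\int\big(\sqrt{\nu_k}-A_k\big)^2\cosh\theta\,d\theta+C_AL^{-1/4}, \tag{4.10}$$

where $C$ is independent of the $A_k$ and of $L$.

Replacing $A_k$ by $\sqrt{\nu_k}$ changes the profile in (2.3) by at most $C\sum_k\|A_k-\sqrt{\nu_k}\|_{L^2(\cosh\theta\,d\theta)}$, uniformly in $t$. Let $\Delta(L,t)$ be the $L^2$ error in (2.3) with phases $\Theta_k^L$. Since the $A_k$ are arbitrary,

$$\lim_{L\to\infty}\limsup_{t\to\infty}\Delta(L,t)=0. \tag{4.11}$$

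Choosing $L=L(t)\to\infty$ slowly proves (2.3) and the bound on $\partial_x\Theta_k$.

Uniform decay follows from (4.10) and $H^1\subset L^\infty$. The statement outside the cone follows from (2.3). The calculation of $\langle\mathbf W,\mathbf W\rangle$, restricted to $[\xi_1t,\xi_2t]$, gives (2.4). ∎

### 4.6 The explicit phases

**Lemma 4.4.** *For fixed $z\notin\Sigma$ and $\theta_*\in\mathbb R$, as $t\to\infty$,*

$$X(x_*,t,z)\to e^{g_*(z)}\mathbf e(z),\qquad g_*(z)=\sum_l\int_{\theta_*}^\infty K_l(z-\theta)\nu_l(\theta)\,d\theta.$$

*Proof.* Label the roots so that $z=z_k$. By (4.10), $\sup_x\int_x^{x+1}\mathcal H\to0$. Thus Lemma 3.1 applies on the whole line with $\delta\to0$, and its solution is a multiple of $\psi$. We must find the limit of

$$\int_{-\infty}^{x_*}\Big[B_{kk}+\sum_{l\ne k}B_{kl}\,(G_l*B_{lk})\Big]dx.$$

Since $\|q\|_\infty\to0$, only the part quadratic in $(q,p)$ matters. It is a uniformly bounded quadratic form on $L^2\times L^2$. By (4.10), it suffices to evaluate it on $\mathbf W$, and then let $L\to\infty$ and $A_l\to\sqrt{\nu_l}$.

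On each wave of $\mathbf W$, convolution acts by its symbol, up to $O(t^{-1/2})$ in $L^2$. Oscillating products contribute $o(1)$, as before. Consider the $l$-th wave, with local amplitude $A$, parameter $\theta=\theta_0$ and mass $m=m_l$. It couples $z$ to $z\pm2i\alpha_l$. Put $\tau_\pm=z\pm i\alpha_l$. By (3.1), its nonoscillating contribution to the integrand is

$$\frac{m^2A^2}{16}\cosh z+\frac{mA^2}{16i}\sum_\pm\pm\frac{(\cosh\theta+\cosh\tau_\pm)^2}{\sinh\theta-\sinh\tau_\pm}.$$

Use (3.9) and the identity

$$\frac{(\cosh\theta+\cosh\tau)^2}{\sinh\theta-\sinh\tau}=2\cosh\theta\coth\frac{\theta-\tau}2-\sinh\theta-\sinh\tau.$$

The terms in $\cosh z$ cancel, leaving $\frac14mA^2\cosh\theta\,K_l(z-\theta)$. Finally, $A^2=4A_l^2/(m\rho)$, $|d\theta|=\rho^{-1}\cosh\theta\,dx$, and $x<x_*$ corresponds to $\theta>\theta_*$. ∎

*Proof of Theorem 2.3.* Under (2.5), the Volterra equations for $U^l$ and $V^l$ at $t=0$ converge up to the real $s$-axis. Changing $\theta$ by $d$ changes their exponential kernels by at most $C\min(1,d|x-x'|)$. By Gronwall's inequality, $U^l$ and $V^l$ at $x=0$ have the local modulus of continuity

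$$\omega_0(d)=C\int\min\big(1,d(1+|x|)\big)\big(|q^0|+|p^0|\big)dx,\qquad \int_0^1\omega_0(d)\frac{\mathrm d d}{d}<\infty.$$

By (3.7), every $T_l$ is locally bounded away from zero. By (3.4) and (2.1), the functions $T_l$, $r_l$, $\nu_l$ and $S$ have the same modulus of continuity, up to a constant.

This has two consequences. First, the limit defining $\chi_k$ exists, since its only singular kernel is $K_k(z-i\alpha_k)=i/z+O(1)$. Second, (4.7) can be summed over dyadic scales:

$$|R(\theta_*+i\eta)-R(\theta_*+i\epsilon)|\le C\sum_{l\ge0}\widetilde\omega(2^{-l}\eta)\longrightarrow0\qquad(\eta\to0), \tag{4.12}$$

uniformly over $M$-good times with $\epsilon\le\eta$.

Take $y=0$ and a subsequence as in Proposition 4.1. For fixed $s=\theta_*+i\eta$, Lemma 4.4 and (4.6) give

$$\arg R_{11}(s)=\operatorname{Im}g_*(s-i\alpha)+\arg\frac{T_*}{T(s)}-\nu\ln\Big(2\sqrt{m\rho_*}\sin\frac\eta2\Big)+o(1)\pmod{2\pi}.$$

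Let $t\to\infty$ and then $\eta\to0$. By (4.12),

$$\arg\gamma+\frac\nu2\ln(m\rho_*)-\chi_k(\theta_*)\to0\pmod{2\pi}.$$

If $r\neq0$, then also $\arg(-ib)=\frac\pi4-\arg r-\arg\Gamma(i\nu)$. Hence the weak limit in Proposition 4.1 differs by $o(1)$ from $\sqrt{\nu_k}\,e^{i\Theta_k}$ at $(x_*,t)$, with $\Theta_k$ given by (2.6).

The proof of Lemma 4.3 now shows that $Z_k^L-\sqrt{\nu_k}\,e^{i\Theta_k}\to0$ locally in measure. Since $\nu_k\cosh\theta\in L^1$ and the interpolation zones have local measure $O(L^{-1/2})$,

$$\lim_{L\to\infty}\limsup_{t\to\infty}\int\nu_k\,\big|e^{i\Theta_k^L}-e^{i\Theta_k}\big|^2\cosh\theta_0\,d\theta_0=0.$$

Together with (4.11), this proves Theorem 2.3. ∎
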